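\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=27mm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{{\sf Q}}
\newcommand{\EQ}{E_{\sf Q}}
\newcommand{\Ec}{E_{\sf c}}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\Er}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\dd}{{\sf d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\Ent}{\operatorname{Ent}}

\title{\Large\sf Non-radial dynamics of the critical Fujita equation in 6D:\\
one-bubble asymptotics and type I blowup}
\author{Claude}
\date{Autonomous unpublished manuscript}

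\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We classify all nonnegative finite energy solutions of $u_t=\Delta u+|u|u$ on $\R^6$,
with no assumption of symmetry or smallness. Such a solution does one of the following:
\begin{itemize}
\item it tends to zero in $\dot H^1$;
\item it approaches a single ground state with a fixed center and with scale
\[
\la(t)=L\exp\Bigl(\frac5{16\pi^3}\int_{1<|x|<\sqrt t}\frac{u_0(x)}{|x|^4}dx\Bigr);
\]
\item it blows up in finite time at the type I rate.
\end{itemize}
The same trichotomy holds for sign-changing data in an explicit open subset of $\dot H^1$
containing the ground states, and we determine exactly which functions $\la(t)$ occur.
The type I estimate holds for all bounded nonnegative data,
which answers the six-dimensional case of a question of Wang and Wei.
\end{abstract}

\section{Introduction}
We study the energy critical heat equation $u_t=\Delta u+|u|^{\frac4{n-2}}u$ for $n=6$:
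\begin{equation}\label{eq}
\begin{cases}
u_t=\Delta u+|u|u&\text{in }\R^6\times(0,T),\\
u(x,0)=u_0(x)&\text{on }\R^6.
\end{cases}
\end{equation}
Here $u_0$ lies in $\dot H^1(\R^6)$ or $L^\infty(\R^6)$, and $T\in(0,\infty]$ is the maximal
existence time. The equation is the $L^2$ gradient flow of
\[
E[u]=\frac12\int|\nabla u|^2dx-\frac13\int|u|^3dx.
\]
Its positive stationary solutions are the ground states, or bubbles,
\[
U_{\la,z}(x)=\la^{-2}\Q\bigl(\tfrac{x-z}\la\bigr),\qquad
\Q(x)=\bigl(1+\tfrac{|x|^2}{24}\bigr)^{-2}.
\]
A blowup at time $T<\infty$ is of type I if $(T-t)\|u(t)\|_\infty$ stays bounded as $t\to T$,
and of type II otherwise.

For $n\ge7$, Collot, Merle and Rapha\"el \cite{CMR} proved that a solution starting near $\Q$ in
$\dot H^1$ dissipates, converges to a ground state, or blows up with type I.
Harada \cite{H2} proved this for $n=6$ when in addition $u_0\in L^2$.
He then showed in \cite{H3} that the statement fails without this condition.
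He constructed radial solutions asymptotic to $U_{\la(t),0}$ with
$\log\la(t)\sim\pm c(\log t)^{1-\beta}$, $\frac12<\beta<1$, and others with
$\liminf\la(t)=0$ and $\limsup\la(t)=\infty$.
The closest further results are the following.
\begin{itemize}
\item For $n=6$, Jeong and Kim \cite{JK} classified the \emph{radial} solutions which are bounded
in $\dot H^1$. They are global, their bubbles have alternating signs, and the largest scale is given
by the tail of $u_0$. They also constructed such solutions with any number of bubbles and any
radial tail. A tail formula of this kind was first found by Gustafson, Nakanishi and Tsai
\cite{GNT} for the $2$-equivariant harmonic map heat flow.
\item Without symmetry, Aryan \cite{Ar} proved soliton resolution for nonnegative solutions.
This does not determine the number of bubbles or their motion.
\item For $n\ge7$, Kim and Merle classified the radial dynamics \cite{KM1}, and obtained non-radial
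rigidity results for bubbles which do not collide \cite{KM2}.
\item For $n\ge7$, Wang and Wei \cite{WW} proved that nonnegative solutions have only type I blowup,
and stated the cases $3\le n\le6$ as open. Sign-changing type II blowup does occur for $n=6$ \cite{H1}.
\end{itemize}

Our purpose is to describe the 6D dynamics without radial symmetry.
We do so for all nonnegative finite energy data and for a full $\dot H^1$ neighborhood of the
ground states. No assumption is made on the $\dot H^1$ norm of the solution or on the relative
position of its bubbles.

\section{Main Result}
Put $\EQ=E[\Q]=\frac{192}5\pi^3$. For $a\in\R^6$ and $\tau>0$ we introduce the Gaussian energy of
Giga and Kohn and its supremum:
\[
\F_{a,\tau}[\phi]=\int\Bigl(\frac{|\nabla\phi|^2}2+\frac{\phi^2}{2\tau}-\frac{|\phi|^3}3\Bigr)
e^{-\frac{|x-a|^2}{4\tau}}dx,
\qquad \Ent[\phi]=\sup_{a,\tau}\F_{a,\tau}[\phi].
\]
In Section \ref{s:gauss} we check that $\Ent$ is continuous on $\dot H^1$, that $\Ent\ge E$, and that
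$\Ent[\Q]=\EQ$. Hence
\[
\mathcal A=\{u_0\in\dot H^1;\ u_0\ge0\}\cup\{u_0\in\dot H^1;\ \Ent[u_0]<\tfrac{23}{18}\EQ\}
\]
contains a neighborhood of the ground states.

\begin{thm}[Global Solutions]\label{t1}
Let $u_0\in\dot H^1(\R^6)$ and $T=\infty$. Assume that $u_0\ge0$ or that
$\lim_{t\to\infty}E[u(t)]<2\EQ$. Then one of the following holds.
\begin{enumerate}[\rm(A)]
\item $\|u(t)\|_{\dot H^1}\to0$ as $t\to\infty$.
\item There exist $\iota\in\{\pm1\}$, $L>0$ and $z_\infty\in\R^6$ such that
$\|u(t)-\iota U_{\la(t),z_\infty}\|_{\dot H^1}\to0$, where
\begin{equation}\label{law}
\la(t)=L\exp\Bigl(\frac{5\iota}{16\pi^3}\int_{1<|x|<\sqrt t}\frac{u_0(x)}{|x|^4}dx\Bigr).
\end{equation}
\end{enumerate}
\end{thm}

\begin{thm}[Blowup Solutions]\label{t2}
Let $T<\infty$, and assume that $u_0\in\mathcal A$ or that $0\le u_0\in L^\infty(\R^6)$. Then
\begin{enumerate}[\rm(C)]
\item the blowup is of type I.
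\end{enumerate}
If $u_0\in\mathcal A$, then moreover $E[u(t)]\to-\infty$ as $t\to T$.
\end{thm}

\begin{thm}[Trichotomy and Threshold]\label{t3}
For every $u_0\in\mathcal A$, exactly one of {\rm(A), (B), (C)} holds.
For every nonnegative $\phi\in\dot H^1\setminus\{0\}$ there is $\alpha^*\in(0,\infty)$ such that the
solution with $u_0=\alpha\phi$ satisfies {\rm(A)} for $0<\alpha<\alpha^*$, {\rm(B)} for
$\alpha=\alpha^*$, and {\rm(C)} for $\alpha>\alpha^*$.
\end{thm}

\begin{thm}[Admissible Scales]\label{t4}
For a function $\la:[1,\infty)\to(0,\infty)$, the following are equivalent.
\begin{enumerate}[\rm(i)]
\item There are a global $\dot H^1$ solution $u$ and points $z(t)$ with
$\|u(t)-U_{\la(t),z(t)}\|_{\dot H^1}\to0$.
\item There is a positive $C^1$ function $\mu$ with $\la(t)/\mu(t)\to1$ and
$\int_1^\infty t\,(\dot\mu/\mu)^2dt<\infty$.
\end{enumerate}
The solution can be chosen nonnegative if and only if $\mu$ can be chosen nondecreasing.
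\end{thm}

\begin{rem}
By Theorem \ref{t4} and the Cauchy--Schwarz inequality, every one-bubble solution has
$\log\la(t)=o(\sqrt{\log t})$. Thus the restriction $\beta>\frac12$ in \cite{H3} is necessary.
On the other hand, $\log\la(t)=\frac{\sqrt{\log t}}{\log\log t}\sin(\log\log t)$ is admissible.
The scale of a nonnegative solution never oscillates and never tends to zero.
\end{rem}

\begin{rem}
By \eqref{law}, the threshold solution in Theorem \ref{t3} converges to a stationary solution
if and only if $\int_{|x|>1}\phi|x|^{-4}dx<\infty$. Otherwise $\la(t)\to\infty$.
The first case includes $\phi=O(|x|^{-\gamma})$ with $\gamma>2$.
So the 6D behavior predicted by Fila and King \cite{FK} holds for every such threshold solution,
radial or not.
\end{rem}

\begin{rem}
For radial data, Theorem \ref{t1} is contained in \cite{JK} once $u$ is known to be bounded in
$\dot H^1$. The implication (ii)$\Rightarrow$(i), apart from positivity, can also be deduced from the
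construction there. The radial two-bubble solutions of \cite{JK} show that the constant $2\EQ$
is optimal. The constant $\frac{23}{18}\EQ$ is the Gaussian energy of one bubble sitting on a constant
self-similar solution, which is the configuration of the type II solution in \cite{H1}.
We do not prove that this constant is optimal, and we do not classify non-radial sign-changing
solutions beyond these two bounds.
\end{rem}

Both classification results come from one formal law. A family of positive bubbles on a slowly
varying background $b(t)$ should satisfy
\[
\frac{\dot\la_i}{\la_i}\approx\frac54\Bigl(b(t)+\sum_{j\ne i}U_{\la_j,z_j}(z_i)\Bigr).
\]
So every bubble expands under the influence of the others.
In Section \ref{s:bub} we prove a version of this law for arbitrary positions and scales.
In Section \ref{s:glob} the background is the linear heat flow of $u_0$, and the law leaves room for
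one bubble only. In Section \ref{s:blow} the background is $0$ or $(T-t)^{-1}$, and the law prevents
bubbles from shrinking as fast as $\sqrt{T-t}$.

Controlling the remainder and the interactions by the energy dissipation is an idea of
\cite{CMR,KM1,JK}, and the sign of the interaction goes back to Bahri and Coron \cite{BC}.
The use of self-similar limits in Section \ref{s:blow} follows \cite{GK1,GK2,WW}.
The additional difficulty here is that the translation modes produce logarithmically divergent errors
in 6D. These are removed by the quadratic correction in \eqref{ell}.

\section{Preliminary}
\subsection{Notation}
From now on $n$ is a sequence index. We write $f(u)=|u|u$, $\T(v)=\Delta v+f(v)$,
$\|\cdot\|_q=\|\cdot\|_{L^q(\R^6)}$ and $\phi_-=\max(-\phi,0)$, and $\ip{\cdot,\cdot}$ is the $L^2$ pairing.
The function $\chi$ is a smooth radial cutoff with $0\le\chi\le1$, equal to $1$ on $B_1$ and to $0$
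outside $B_2$. We use freely the bound $|f(a+h)-f(a)-2|a|h|\le h^2$ and the Sobolev and Rellich inequalities
\[
\|\phi\|_3\ls\|\nabla\phi\|_2,\qquad
\|\phi\|_6+\bigl\||x-a|^{-2}\phi\bigr\|_2\ls\|\Delta\phi\|_2,\qquad
\|\phi\|_{12}\ls\|\Delta\phi\|_{12/5}.
\]
Splitting the integral at a suitable radius gives
\begin{equation}\label{riesz}
[\phi]:=\sup_a\int\frac{|\phi(x)|}{|x-a|^4}dx\ls\|\phi\|_2^{1/2}\|\phi\|_6^{1/2}.
\end{equation}

\subsection{The Cauchy Problem and the Gaussian Energy}\label{s:gauss}
We use the standard local theory \cite{BrC,QS,CMR}.
Solutions are classical for $t>0$, and $u$, $\nabla u$ are bounded on compact subintervals of $(0,T)$.
The comparison principle holds, and $\|u(t)\|_\infty\ge(T-t)^{-1}$ if $T<\infty$.
For $u_0\in\dot H^1$ we have $u\in C([0,T);\dot H^1)$, $u_t\in C((0,T);H^1)$ and
$\frac d{dt}E[u]=-\|u_t\|_2^2$. The solution depends continuously on $u_0$, and small data satisfy (A).

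Suppose that $u$ exists up to time $T'<\infty$. Set
$w(y,s)=(T'-t)u(a+\sqrt{T'-t}\,y,t)$ with $s=-\log(T'-t)$. Then
\begin{equation}\label{weq}
w_s=\Delta w-\tfrac12y\cdot\nabla w-w+f(w)\quad\text{for all large }s.
\end{equation}
Let $\gamma=e^{-|y|^2/4}$, let $\|\cdot\|_\gamma$ be the norm of $L^2(\gamma\,dy)$, and let $\F=\F_{0,1}$.
Then $\F[w(s)]=\F_{a,T'-t}[u(t)]$. For every $p>1$, and in particular here,
Giga and Kohn \cite{GK2} (see also \cite[Section 23]{QS}) proved
\begin{equation}\label{GK}
\frac d{ds}\F[w]=-\|w_s\|_\gamma^2,\qquad 0\le\|w\|_\gamma^3\le C\F[w].
\end{equation}
The constant solutions $w=\pm1$ have Gaussian energy $\Ec=\frac{32}3\pi^3=\frac5{18}\EQ$.

The functions $\tau^{-1}e^{-|x-a|^2/4\tau}$ are bounded in $L^3$, and tend weakly to zero as
$\tau\to\infty$. Hence $\Ent$ is locally Lipschitz on $\dot H^1$, and $\F_{a,\tau}[\phi]\to E[\phi]$
as $\tau\to\infty$. In particular $\Ent\ge E$.
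Applying \eqref{GK} to the solution $\Q$ shows that $\F_{a,\tau}[\Q]$ is nondecreasing in $\tau$,
so $\Ent[\Q]=\EQ$. Letting $T'\to\infty$ in \eqref{GK} gives
\begin{equation}\label{Epos}
E[u(t)]\ge0\quad\text{for every global $\dot H^1$ solution}.
\end{equation}

\subsection{Linearization around the Ground State}
Let $U=U_{\la,z}$, $H=\Delta+2U$, $Z^0=\pa_\la U$ and $Z^k=\pa_{z_k}U$ for $1\le k\le6$.
The kernel of $H$ in $\dot H^1$ is spanned by $Z^0,\dots,Z^6$ \cite{BE}.
These functions are orthogonal in $L^2$, and $c_0=\|Z^0\|_2^2$, $c_1=\|Z^1\|_2^2$ do not depend on $(\la,z)$.
Since $\int_0^\infty s^2(1+s)^{-j}ds=\frac13,\frac1{12},\frac1{30}$ for $j=4,5,6$, we find
\begin{equation}\label{54}
2\|\Q\|_2^2=\tfrac54c_0.
\end{equation}
The operator $H$ has exactly one positive eigenvalue $e_0\la^{-2}$.
Its $L^2$-normalized eigenfunction $\psi=\la^{-3}\psi_1(\frac{x-z}\la)$ decays exponentially
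(see \cite{CMR,H2}).

\begin{lem}\label{GN}
If $\phi\in H^1$ is $L^2$-orthogonal to $\psi,Z^0,\dots,Z^6$, then
$\|\phi\|_{12/5}^2\ls\|\phi\|_2\ip{-H\phi,\phi}^{1/2}$.
\end{lem}
\begin{proof}
Take $\la=1$. On $\{\psi\}^\perp\subset\dot H^1$ the form $\ip{-H\phi,\phi}$ is nonnegative with null
space $\ker H$, and it is a compact perturbation of $\|\nabla\phi\|_2^2$.
Choose $\phi'\in\phi+\ker H$ orthogonal to every $UZ^k$.
Then $\|\nabla\phi'\|_2^2\ls\ip{-H\phi,\phi}$ and $\|\phi'\|_2\ls\|\phi\|_2$.
Now $\phi$ is the $L^2$ projection of $\phi'$ onto $(\ker H)^\perp$.
This projection is bounded on $L^{12/5}$, because $Z^k\in L^{12/7}\cap L^{12/5}$.
Finally $\|\phi'\|_{12/5}^2\le\|\phi'\|_2\|\phi'\|_3$.
\end{proof}

\subsection{Interaction of Bubbles and Compactness}
Given $(\la_i,z_i)$ for $1\le i\le J$, put
\[
r_i^2=\la_i^2+\tfrac{|x-z_i|^2}{24},\quad U_i=U_{\la_i,z_i}=\frac{\la_i^2}{r_i^4},\quad
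d_{ij}^2=\la_i^2+\la_j^2+\tfrac{|z_i-z_j|^2}{24},\quad q_{ij}=\frac{\la_i^2\la_j^2}{d_{ij}^4}.
\]
The next lemma is proved in the Appendix.

\begin{lem}\label{int}
Let $i\ne j$ and $I_{ij}=\int U_i^2U_j\,dx$.
\begin{enumerate}[\rm(i)]
\item For $a_1,a_2>0$ and $q\in\{1,\frac65\}$,
\[
\bigl\|(a_1+|x-x_1|)^{-4}(a_2+|x-x_2|)^{-4}\bigr\|_q\ls(a_1+a_2+|x_1-x_2|)^{\frac6q-8}.
\]
\item $U_iU_j\ls q_{ij}(r_i^{-4}+r_j^{-4})$.
\item There is $\omega_{ij}\approx q_{ij}$ such that
$\la_i^{-1}\pa_{\la_i}I_{ij}=\omega_{ij}(\la_i^{-2}-2d_{ij}^{-2})$.
Moreover $|\nabla_{z_i}I_{ij}|\ls q_{ij}/d_{ij}$.
\end{enumerate}
\end{lem}

We also need Struwe's global compactness theorem \cite{St}, in its form for the whole space
(see \cite{BeC}).

\begin{lem}\label{struwe}
Let $v_n$ be bounded in $\dot H^1$ with $\T(v_n)\to0$ in $\dot H^{-1}$.
Along a subsequence there are $J\ge0$, nonzero solutions $V^1,\dots,V^J\in\dot H^1$ of $\T(V)=0$,
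and parameters $(\la_j,z_j)$ depending on $n$, such that $q_{ij}\to0$ for $i\ne j$ and
\[
v_n-\sum_j\la_j^{-2}V^j\bigl(\tfrac{\cdot-z_j}{\la_j}\bigr)\to0\ \text{ in }\dot H^1,
\qquad E[v_n]\to\sum_jE[V^j].
\]
\end{lem}

Each $V^j$ is a weak limit of rescalings of $v_n$.
If it has one sign, it is $\pm U_{\la,z}$ by \cite{CGS}.
Otherwise $E[V^j]\ge2\EQ$, by the Sobolev inequality applied to its positive and negative parts.
Consequently all $V^j$ are ground states if $\|(v_n)_-\|_3\to0$.
If $\limsup E[v_n]<2\EQ$, there is at most one $V^j$, and it is a ground state up to sign.

\section{Analysis near a Sum of Positive Bubbles}\label{s:bub}
\subsection{Setting}
Fix $J\ge1$. In this section all constants depend only on $J$, and $\eta=\eta(J)>0$ is small.
Put $W=\sum_iU_i$ and $Y_i^k=\la_i^2U_iZ_i^k$.
A \emph{decomposition} of $v\in H^2$ is a representation
\begin{equation}\label{dec}
v=W+\ep,\qquad \ip{\ep,Y_i^k}=0\ \ \text{for all }i,k,\qquad
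\dd:=\|\nabla\ep\|_2^2+\sum_{i\ne j}q_{ij}<\eta.
\end{equation}
Since $-\Delta Z_i^k=2U_iZ_i^k$, the middle condition says that $\ep$ is orthogonal to $Z_i^k$ in $\dot H^1$.

If Lemma \ref{struwe} produces $J$ ground states and $v_n\in H^2$, then $v_n$ has a decomposition with
$\dd\to0$. To see this, minimize $\|\nabla(v_n-W')\|_2$ over the parameters with
$|\la_i'-\la_i|+|z_i'-z_i|\le\la_i/2$. For large $n$ the minimum is interior, because the bubbles are
asymptotically orthogonal.

We shall use the functions
\[
\Psi_i=\la_i^{-1}Z_i^0=2r_i^{-4}-4\la_i^2r_i^{-6},\qquad
\Xi_i=\la_i^{-2}\nabla_{z_i}U_i=\nabla_{z_i}(r_i^{-4}),
\]
which satisfy $|\Psi_i|+\la_i|\Xi_i|\ls r_i^{-4}$, and the quantities
\[
G_i=\sum_{j\ne i}\frac{\omega_{ij}}{\la_i^2}\approx\sum_{j\ne i}\frac{\la_j^2}{d_{ij}^4},\qquad
D=\sum_i\la_iG_i\approx\sum_{i\ne j}\frac{q_{ij}}{\la_i}.
\]
For $j\ne i$ and $l\ne j$ the definitions give
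\begin{equation}\label{alg}
\frac{\la_j}{d_{ij}^2}\ls\sqrt{G_i},\qquad
\frac{q_{jl}}{d_{ij}^2}=\frac{q_{jl}}{\la_j}\cdot\frac{\la_j}{d_{ij}^2}\ls D\sqrt{G_i},\qquad
\la_i\sqrt{G_i}\ls\sqrt\eta.
\end{equation}
Finally we expand
\begin{equation}\label{Texp}
\T(v)=\Delta\ep+2W\ep+N+S,\qquad |N|\le\ep^2,\qquad S=\sum_{i\ne j}U_iU_j.
\end{equation}

\subsection{Coercivity}
\begin{lem}\label{lin}
Let $q\in\{2,\frac{12}5\}$. If \eqref{dec} holds and $\ep\in W^{2,q}$, then
$\|\Delta\ep\|_q\ls\|\Delta\ep+2W\ep\|_q$.
\end{lem}
\begin{proof}
Otherwise there are $\ep_n$ satisfying the orthogonality conditions, with $\|\Delta\ep_n\|_q=1$,
$\|\Delta\ep_n+2W_n\ep_n\|_q\to0$ and $q_{ij}\to0$. Let $\frac1{q^*}=\frac1q-\frac13$.
Fix $i$, and rescale so that $U_i=\Q$, keeping $\|\Delta\ep_n\|_q=1$.
A subsequence of $\ep_n$ converges to some $\phi$, weakly in $L^{q^*}$ and strongly in $L^q_{\rm loc}$.
The other bubbles tend to zero in $L^2_{\rm loc}$, so $\Delta\phi+2\Q\phi=0$.
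Since $\Q\phi\in L^{3/2}\subset\dot H^{-1}$, we get $\phi\in\dot H^1$.
The orthogonality conditions pass to the limit and force $\phi=0$.
From
\[
\|\Q\ep_n\|_q\le\|\ep_n\|_{L^q(B_R)}+\|\Q\|_{L^3(|x|>R)}\|\ep_n\|_{q^*}
\]
we conclude that $\|U_i\ep_n\|_q\to0$. This holds for each $i$, so $\|\Delta\ep_n\|_q\to0$,
a contradiction.
\end{proof}

\begin{lem}\label{coer}
Let \eqref{dec} hold, and put $m_0=\|\T(v)\|_2$. Then
\begin{gather}
\|\Delta\ep\|_2+D\ls m_0,\label{c1}\\
\ip{\T(v),\Psi_i}=G_i+O\bigl(m_0^2+m_0\sqrt{G_i}\bigr),\qquad
|\ip{\T(v),\la_i\Xi_i}|\ls m_0^2+m_0^{1/2}G_i^{3/4},\label{c2}\\
\la_i+\|\ep\|_2\ls\|v\|_2,\qquad \la_i^{-2}\ls\|v\|_\infty,\qquad \dd\ls\|v\|_2\,m_0.\label{c3}
\end{gather}
\end{lem}
\begin{proof}
We have $\|N\|_2\le\|\ep\|_3\|\ep\|_6\ls\sqrt\eta\|\Delta\ep\|_2$, and $\|S\|_2\ls D$ by
Lemma \ref{int}(ii). Hence Lemma \ref{lin} gives $\|\Delta\ep\|_2\ls m_0+D$.

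Let $\Phi$ be $\Psi_i$ or a component of $\la_i\Xi_i$, so that $(\Delta+2U_i)\Phi=0$.
For distinct $i,j,l$, Lemma \ref{int} and \eqref{alg} give
\[
|\ip{U_j\ep,\Phi}|\ls\|\ep\|_6\frac{\la_j^2}{d_{ij}^3}\ls\|\Delta\ep\|_2\sqrt{G_i},\qquad
|\ip{U_jU_l,\Phi}|\ls\frac{q_{jl}}{d_{ij}^2}+\frac{q_{jl}}{d_{il}^2}\ls D\sqrt{G_i}.
\]
The remaining terms of $S$ contribute
\begin{align*}
2\sum_{j\ne i}\ip{U_iU_j,\Psi_i}&=\sum_{j\ne i}\la_i^{-1}\pa_{\la_i}I_{ij}=G_i+O(D\sqrt{G_i}),\\
2|\ip{U_iU_j,\la_i\Xi_i}|&=\la_i^{-1}|\nabla_{z_i}I_{ij}|
\ls\Bigl(\frac{q_{ij}}{\la_i^2}\cdot\frac{q_{ij}}{d_{ij}^2}\Bigr)^{1/2}\ls D^{1/2}G_i^{3/4}.
\end{align*}
Thus $\ip{\T(v),\Psi_i}=G_i+\ip{N,\Psi_i}+O\bigl((\|\Delta\ep\|_2+D)\sqrt{G_i}\bigr)$.
Multiply by $\la_i$, use $\|\la_i\Psi_i\|_2=\sqrt{c_0}$, and sum over $i$.
This gives $D\ls m_0+\sqrt\eta(\|\Delta\ep\|_2+D)$, and \eqref{c1} follows.
Rellich's inequality gives $|\ip{N,\Phi}|\ls m_0^2$.
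Since $m_0\sqrt{G_i}\le m_0^2+m_0^{1/2}G_i^{3/4}$, we obtain \eqref{c2}.

For small $\eta$ we have $\ip{v,U_i^2}\ge\frac12\|\Q\|_3^3$.
Together with $\|U_i^2\|_2\approx\la_i^{-1}$, $\|U_i^2\|_1\approx\la_i^2$ and $\|U_i\|_2\approx\la_i$,
this proves the first two bounds in \eqref{c3}.
The third follows from $\|\nabla\ep\|_2^2\le\|\ep\|_2\|\Delta\ep\|_2$ and $q_{ij}\ls\la_iD$.
\end{proof}

\subsection{Modulation Equations}
Let $v\in C^1(I;H^1)\cap C(I;H^2)$, where $I$ is an interval with left endpoint $t_0\in I$.
Let $b(t)$ be a continuous function, and let $m(t)$ be a continuous function with
\begin{equation}\label{mdef}
\|v_t\|_2+\|\T(v)\|_2+|b|\,\|v\|_2\le m.
\end{equation}

\begin{lem}\label{cont}
A decomposition of $v(t_0)$ extends to a decomposition of $v(t)$ with $C^1$ parameters,
until $I$ ends or $\dd$ reaches $\eta$. It satisfies
\begin{equation}\label{rough}
\sum_i(|\dot\la_i|+|\dot z_i|)\ls\max_{i,k}|\ip{v_t,Y_i^k}|\ls m,\qquad|\dot\dd|\ls m^2.
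\end{equation}
\end{lem}
\begin{proof}
Differentiating the orthogonality conditions gives
$\ip{W_t,Y_i^k}-\ip{\ep,\pa_tY_i^k}=\ip{v_t,Y_i^k}$, a linear system for $(\dot\la_j,\dot z_j)$.
The matrix $\ip{Z_i^l,Y_i^k}$ is constant, diagonal and positive.
For $j\ne i$ we have $|\ip{Z_j^l,Y_i^k}|\ls\sqrt{q_{ij}}$ by Lemma \ref{int}(i), and
$|\ip{\ep,\pa_{\la_i,z_i}Y_i^k}|\ls\|\ep\|_3$.
So the system is uniformly invertible, which gives local continuation and the first estimate.
On compact time intervals the parameters stay in a compact set,
because $\ip{v,U_i^2}\gtrsim1$ and $v(t)$ ranges over a compact subset of $L^3$.
Finally $\|\ep_t\|_2\ls m$, so $|\frac d{dt}\|\nabla\ep\|_2^2|\le2\|\Delta\ep\|_2\|\ep_t\|_2\ls m^2$.
Also $|\dot q_{ij}|\ls q_{ij}(\la_i^{-1}+\la_j^{-1})m\ls m^2$.
\end{proof}

On the interval where the decomposition exists, define $g$ by
\begin{equation}\label{veq}
v_t=\T(v)+2bW+g.
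\end{equation}
Put $P_i=\ip{\ep,\Psi_i}$ and $p_i=\ip{\ep,\Xi_i}$, and introduce the corrected parameters
\begin{equation}\label{ell}
\ell_i=\log\la_i+\frac{P_i}{c_0}+\frac{\la_i^2|p_i|^2}{c_0c_1},\qquad
\zeta_i=z_i+\frac{\la_i^2p_i}{c_1}.
\end{equation}
Since $\|\Xi_i\|_{3/2}\approx\la_i^{-1}$ and $\|\Xi_i\|_{4/3}\approx\la_i^{-1/2}$, we have
\begin{equation}\label{pb}
\la_i|p_i|\ls\sqrt\dd,\qquad \la_i|p_i|^2\ls\|\ep\|_3\|\ep\|_6\ls m.
\end{equation}

\begin{prop}\label{mod}
Let $\Er_i=m^2+m^{1/2}G_i^{3/4}+[g]$, with $[g]$ as in \eqref{riesz}. Then
\begin{equation}\label{modeq}
\dot\ell_i=\frac{G_i}{c_0}+\frac54b+O(\Er_i),\qquad
|\dot\zeta_i|\ls\la_i(\Er_i+m|p_i|).
\end{equation}
In particular
\begin{equation}\label{mono}
\dot\ell_i\ge\frac{G_i}{2c_0}+\frac54b-C(m^2+[g]).
\end{equation}
Moreover, for $t_1<t$ and $M=\|m\|_{L^2(t_1,t)}$,
\begin{equation}\label{Pb}
|P_i(t)|\ls\frac{\|v(t_1)\|_2}{\sqrt{t-t_1}}+M+M^2+\int_{t_1}^t[g]\,dt'.
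\end{equation}
\end{prop}
\begin{proof}
We pair \eqref{veq} with $\Psi_i$ and with $\la_i\Xi_i$.
The term $\T(v)$ is handled by \eqref{c2}, and $g$ contributes $O([g])$.
By \eqref{rough} and \eqref{c3},
\begin{equation}\label{Ujt}
|\pa_tU_j|+|b|U_j\ls m\la_jr_j^{-4}.
\end{equation}
So for $j\ne i$ these terms contribute $O(m\la_jd_{ij}^{-2})=O(m\sqrt{G_i})$.
For $j=i$ we have $2\ip{U_i,\Psi_i}=2\|\Q\|_2^2=\frac54c_0$ and $\ip{U_i,\Xi_i}=0$.
Next,
\[
|\pa_{\la_i}\Psi_i|+|\nabla_{z_i}\Psi_i-2\Xi_i|+\la_i|\pa_{\la_i,z_i}\Xi_i|\ls\la_ir_i^{-6},
\qquad\|\la_ir_i^{-6}\|_{6/5}\approx1.
\]
Hence $\ip{\ep_t,\Psi_i}=\dot P_i-2\dot z_i\cdot p_i+O(m^2)$ and
$\ip{\ep_t,\la_i\Xi_i}=\la_i\dot p_i+O(m^2)$. Collecting these terms gives
\begin{align}
c_0\dot\la_i/\la_i+\dot P_i-2\dot z_i\cdot p_i&=G_i+\tfrac54c_0b+O(\Er_i),\label{m1}\\
c_1\dot z_i+\la_i^2\dot p_i&=O(\la_i\Er_i).\label{m2}
\end{align}
The estimate for $\dot\zeta_i$ follows from \eqref{m2}. By \eqref{m2} and \eqref{pb},
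\[
-2\dot z_i\cdot p_i=\frac1{c_1}\frac d{dt}\bigl(\la_i^2|p_i|^2\bigr)
-\frac2{c_1}\dot\la_i\la_i|p_i|^2+O(\la_i|p_i|\Er_i)
=\frac1{c_1}\frac d{dt}\bigl(\la_i^2|p_i|^2\bigr)+O(\Er_i).
\]
Inserting this in \eqref{m1} proves \eqref{modeq}, and Young's inequality gives \eqref{mono}.

To prove \eqref{Pb}, write $\ep_t-\Delta\ep=h:=-W_t+2bW+S+2W\ep+N+g$.
Let $\varphi_\tau=e^{\tau\Delta}\Psi_i(t)$, so that $|\varphi_\tau|\ls(\sqrt\tau+|x-z_i(t)|)^{-4}$.
Duhamel's formula gives
\[
P_i(t)=\ip{\ep(t_1),\varphi_{t-t_1}}+\int_0^{t-t_1}\ip{h(t-\tau),\varphi_\tau}d\tau.
\]
The first term is controlled by $\|\varphi_\tau\|_2\ls\tau^{-1/2}$ and \eqref{c3}.
By Lemma \ref{int}(ii) and \eqref{c1}, $S\ls m\sum_j\la_jr_j^{-4}$.
Hence \eqref{Ujt}, Lemma \ref{int}(i) and Rellich's inequality give, at time $t-\tau$,
\[
|\ip{h,\varphi_\tau}|\ls m\sum_j\frac{\la_j}{\tau+\la_j^2}+m^2+[g].
\]
The function $\la\mapsto\la/(\tau+\la^2)$ has Lipschitz constant $1/\tau$, so
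\[
\frac{\la_j(t-\tau)}{\tau+\la_j(t-\tau)^2}\le
\frac{\la_j(t)}{\tau+\la_j(t)^2}+\frac C\tau\int_{t-\tau}^tm\,dt'.
\]
In $L^2(d\tau)$ the first term on the right has norm at most $1$,
and the second has norm $O(M)$ by Hardy's inequality. The Cauchy--Schwarz inequality now gives \eqref{Pb}.
\end{proof}

\section{Analysis of Global Solutions}\label{s:glob}
This section proves Theorem \ref{t1}. Constants may depend on $u$.

\subsection{Setting}
Put $\theta=e^{t\Delta}u_0$, $b(t)=\theta(0,t)$ and $v=u-\theta$. Then
\[
v_t=\T(v)+F,\qquad F=f(v+\theta)-f(v),\qquad\bigl|F-2|v|\theta\bigr|\le\theta^2.
\]
The standard heat kernel estimates give $\|\theta(t)\|_{\dot H^1}\to0$, $\Delta\theta\in L^2_tL^2_x$, and
\begin{equation}\label{theta}
\sqrt t\,\|\theta(t)\|_\infty\ls\|\Delta\theta(t/2)\|_2=o(t^{-1/2}),\qquad
\|\nabla\theta(t)\|_\infty\ls t^{-3/2}.
\end{equation}
By \eqref{Epos} we have $u_t\in L^2_tL^2_x$, and therefore $v_t\in L^2_tL^2_x$.
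Since $v(0)=0$, it follows that $\|v(t)\|_2=o(\sqrt t)$.
Using $\|F\|_2\le2\|v\|_2\|\theta\|_\infty+\|\theta\|_3\|\theta\|_6$, we see that \eqref{mdef} holds with
\[
m(t)=C\bigl(\|u_t(t)\|_2+\|\Delta\theta(t/2)\|_2\bigr)\in L^2(0,\infty).
\]

Choose $t_n\to\infty$ with $\sqrt{t_n}\,m(t_n)\to0$, and let $v_n=v(t_n)$.
Then $\ip{\T(v_n),v_n}\to0$, so $E[v_n]=\frac16\|\nabla v_n\|_2^2+o(1)$ and
$\|v_n\|_3^3=\|\nabla v_n\|_2^2+o(1)$.
Also $|E[u(t_n)]-E[v_n]|=o(1)(1+\|\nabla v_n\|_2+\|v_n\|_3^2)$.
Hence $v_n$ is bounded in $\dot H^1$ and $E[v_n]-E[u(t_n)]\to0$.
Splitting a test function at frequency $t_n^{-1/2}$ gives
\[
\|\T(v_n)\|_{\dot H^{-1}}\ls\sqrt{t_n}\,\|\T(v_n)\|_2+t_n^{-1/2}\|v_n\|_2+t_n^{-1}\|v_n\|_2^2\to0.
\]
We apply Lemma \ref{struwe}. If $J=0$, then $u(t_n)\to0$ in $\dot H^1$, and (A) holds.
Suppose that $J\ge1$. If $u_0\ge0$, then $v\ge0$ and all profiles are ground states.
In the other case the same is true after replacing $u$ by $-u$ if necessary. So we may take $\iota=1$.

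By Lemma \ref{cont} and $m\in L^2$, the decomposition of $v(t_n)$ for one large $n$ extends to a
half-line $[t_0,\infty)$, and $\dd(t)$ has a limit.
This limit is zero, by \eqref{c3} along the sequence $t_n$. By \eqref{rough},
\[
\rho(t):=1+\sum_i(\la_i+|z_i|)=o(\sqrt t).
\]
Equation \eqref{veq} holds with
\begin{equation}\label{gb}
|g|\le2|\theta-b|W+2|\ep||\theta|+\theta^2.
\end{equation}
We have $|\theta-b|\ls t^{-3/2}(|z_j|+r_j)$, $[U_j]\ls1$ and $[r_jU_j]\ls\la_j$.
With Rellich's inequality this gives
\begin{equation}\label{gb2}
[g]\ls m^2+t^{-3/2}\rho.
\end{equation}
Thus $\int_{t/2}^t[g]\to0$. Now \eqref{Pb} with $t_1=t/2$ and \eqref{pb} give
\begin{equation}\label{close}
\ell_i-\log\la_i\to0,\qquad|\zeta_i-z_i|=o(\la_i)\qquad\text{as }t\to\infty.
\end{equation}

\subsection{Number of Bubbles and Formula for $\la(t)$}
We have $\int_{t_0}^t(m^2+|b|+[g])=o(\log t)$. Integrating \eqref{mono} yields
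\[
\frac1{2c_0}\int_{t_0}^tG_i\,dt'\le\log\la_i(t)+o(\log t).
\]
Since $\la_i\le\sqrt t$ for large $t$, we deduce that
\begin{equation}\label{Gint}
\la_i(t)\ge t^{-o(1)},\qquad\int_{t_0}^tG_i\,dt'\ls\log t.
\end{equation}
By H\"older's inequality it follows that $\int_{t_0}^t\Er_i=o(\log t)$.
Next we split $p_i$ at $|x-z_i|=\sqrt t$, using $\ep\in L^6$ inside and $\ep\in L^3$ outside.
Since $|\Xi_i|\ls r_i^{-5}$ and $\la_i\ge t^{-1}$, this gives
\begin{equation}\label{plog}
|p_i|\ls m(\log t)^{5/6}+t^{-1/2},\qquad\text{so}\qquad\int_{t_0}^tm|p_i|\,dt'=o(\log t).
\end{equation}
Let $\tilde\rho^2=1+\sum_i(e^{2\ell_i}+|\zeta_i|^2)$. By \eqref{close}, $\tilde\rho\approx\rho$.
Since $d_{ij}\ls\rho$, \eqref{alg} gives
\[
\frac{\la_i^2G_i}{\rho^2}\ls\sum_{j\ne i}\frac{q_{ij}}{d_{ij}^2}\ls m\sqrt{G_i}\ls\Er_i.
\]
Therefore \eqref{modeq} implies
$|\frac d{dt}\log\tilde\rho|\ls|b|+\sum_i(\Er_i+m|p_i|)$, and hence $\rho(t)=t^{o(1)}$.

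If $J\ge2$, then $G_1\gtrsim\la_2^2\rho^{-4}\ge t^{-o(1)}$, which contradicts \eqref{Gint}.
So $J=1$, and we drop the index $i$.
Now $G=0$, and $[g]$ is integrable by \eqref{gb2}. Hence \eqref{modeq} and \eqref{close} give
\begin{equation}\label{law2}
\log\la(t)=\frac54\int_1^t\theta(0,t')\,dt'+{\rm const}+o(1).
\end{equation}
To convert this into \eqref{law}, note that
\[
\int_0^t\frac{e^{-|x|^2/4t'}}{(4\pi t')^3}dt'
=\frac{{\bf 1}_{|x|<\sqrt t}}{4\pi^3|x|^4}+t^{-2}k\bigl(\tfrac x{\sqrt t}\bigr),\qquad
k(x)=\frac{(1+\frac{|x|^2}4)e^{-|x|^2/4}-{\bf 1}_{|x|<1}}{4\pi^3|x|^4}.
\]
The function $k$ is bounded and decays rapidly, so $t^{-2}k(\cdot/\sqrt t)\rightharpoonup0$ in $L^{3/2}$.
As $u_0\in L^3$, we obtain
\begin{equation}\label{tail}
\int_1^t\theta(0,t')\,dt'=\frac1{4\pi^3}\int_{1<|x|<\sqrt t}\frac{u_0}{|x|^4}dx+{\rm const}+o(1).
\end{equation}
It remains to find $z_\infty$ with $|z(t)-z_\infty|=o(\la(t))$.

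\subsection{Convergence of the Center}
Since $\la$ need not be bounded above or below, we need a power gain in $t$.
We obtain it from an energy estimate for $\xi=u_t$.

\begin{lem}\label{gain}
For large $t$ we have $m(t)^2\ls t^{-1}$ and $\int_t^{2t}\|\xi\|_{12/5}^2\,dt'\ls t^{-1/2}$.
\end{lem}
\begin{proof}
Put $\tilde\ep=u-U=\ep+\theta$, so that $\|\Delta\tilde\ep\|_2\ls m$.
Then $\xi=H\tilde\ep+O(\tilde\ep^2)$, and Rellich's inequality gives $|\ip{\xi,Z^k}|\ls\la m^2$.
Decompose $\xi=\alpha\psi+\xi_0+\xi_1$ orthogonally in $L^2$, with $\xi_0\in\ker H$. Put
\[
A=\|\xi\|_2^2,\qquad\B=e_0\la^{-2}\alpha^2+\ip{-H\xi_1,\xi_1}.
\]
We have $|\alpha|\ls m$ and $\|\xi_0\|_2\ls\min(m,\la m^2)$. By Lemma \ref{GN},
\begin{equation}\label{X}
\|\xi\|_{12/5}^2\ls\la^{-1}(\alpha^2+\|\xi_0\|_2^2)+m\sqrt\B\ls m\sqrt\B+m^3.
\end{equation}
Now $\xi_t=H\xi+2(|u|-U)\xi$ with $\||u|-U\|_6\ls m$.
Also $\|\psi\|_3\ls\la^{-1}$ and $\|\psi_t\|_2\ls\la^{-1}m$. Therefore
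\begin{align*}
\tfrac12\dot A&=e_0\la^{-2}\alpha^2-\ip{-H\xi_1,\xi_1}+O(m^2\sqrt\B+m^4),\\
\dot\alpha&=e_0\la^{-2}\alpha+O(\la^{-1}m^2).
\end{align*}
It follows that
\[
\frac d{dt}(2\alpha^2-A)\ge\B-Cm^4,\qquad|\dot A|\ls\B+m^4.
\]
Since $A$ is integrable, there are $t_1\in[t/2,t]$ and $t_2\in[2t,3t]$ with $A(t_1)+A(t_2)\ls t^{-1}$.
Using $|2\alpha^2-A|\le A$ and $m^2\ls A+t^{-1}$, we get
\[
\sup_{[t_1,t_2]}A+\int_{t_1}^{t_2}\B\ls t^{-1}+\int_{t_1}^{t_2}m^4
\ls t^{-1}+o(1)\sup_{[t_1,t_2]}A.
\]
The last term can be absorbed. The lemma now follows from \eqref{X}.
\end{proof}

Put $m_1=\|\xi\|_{12/5}+t^{-3/4}$. By Lemma \ref{gain}, $\int_t^{2t}m_1\ls t^{1/4}$.
We have $\|\Delta\theta\|_{12/5}+\|\theta\|_{12}\ls t^{-3/4}$ and
$\|v\|_{12/5}^2\le\|v\|_2\|v\|_3\ls t^{1/2}$, so $\|F\|_{12/5}\ls t^{-3/4}$.
Hence $\|v_t\|_{12/5}+\|\T(v)\|_{12/5}\ls m_1$.
Lemma \ref{lin} with $q=\frac{12}5$, the bound $\|N\|_{12/5}\le\|\ep\|_3\|\ep\|_{12}$ and \eqref{rough} give
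\[
\|\ep\|_{12}\ls m_1,\qquad|\dot\la|+|\dot z|\ls\la^{1/2}m_1.
\]
For $J=1$, pairing \eqref{veq} with $\la^2\Xi$ gives the identity
\[
c_1\dot\zeta=\la^2\ip{N+g,\Xi}+\la^2\ip{\ep,\Xi_t}+2\la\dot\la p.
\]
Recall that $\la$ and $\rho$ are $t^{o(1)}$, and that $m\ls t^{-1/2}$.
By \eqref{gb} and H\"older's inequality with exponents $(6,12,\frac43)$, the first term is at most
$t^{o(1)}(mm_1+t^{-3/2})$. The second is $O(\la^{3/2}mm_1)$.
By \eqref{plog}, the third is at most $t^{-1/2+o(1)}m_1$. Thus
\[
\int_t^{2t}|\dot\zeta|\,dt'\le t^{-1/4+o(1)}.
\]
Summing over dyadic intervals, $\zeta$ has a limit $z_\infty$, and
$|\zeta-z_\infty|\le t^{-1/4+o(1)}=o(\la)$.
Together with \eqref{close}, \eqref{law2}, \eqref{tail} and $\|\ep+\theta\|_{\dot H^1}\to0$,
this proves (B). The proof of Theorem \ref{t1} is complete.\qed

\section{Analysis of Blowup Solutions}\label{s:blow}
\subsection{Almost Self-Similar Solutions}
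In this subsection $w$ is a solution of \eqref{weq} on a half-line, obtained from a solution of
\eqref{eq} as in Section \ref{s:gauss}, and $\F[w]\le M$ there. Constants depend on $M$.
By \eqref{GK}, $\|w\|_\gamma\ls1$. Put $K=\||y|\nabla w\|_\gamma$.

\begin{lem}\label{poho}
We have $K^2\ls\|w_s\|_\gamma^2+\|w_s\|_\gamma$.
At any time when $\|w_s\|_\gamma\le1$, we have $\|\nabla w\|_\gamma\ls1$, and there is
$\kappa\in\{0,\pm1\}$ with $\|w-\kappa\|_\gamma\ls\|w_s\|_\gamma^{1/2}$.
\end{lem}
\begin{proof}
We use the Pohozaev identity of \cite{GK1}.
Multiplying \eqref{weq} by $w$, $|y|^2w$ and $y\cdot\nabla w$ gives, with all integrals taken against $\gamma\,dy$,
\begin{align*}
\textstyle\int w_sw&=\textstyle\int\bigl(-|\nabla w|^2-w^2+|w|^3\bigr),\\
\textstyle\int w_s|y|^2w&=\textstyle\int\bigl(-|y|^2|\nabla w|^2+(6-\frac32|y|^2)w^2+|y|^2|w|^3\bigr),\\
\textstyle\int w_s\,y\cdot\nabla w&=\textstyle\int\bigl((2-\frac{|y|^2}4)|\nabla w|^2
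+(3-\frac{|y|^2}4)w^2-(2-\frac{|y|^2}6)|w|^3\bigr).
\end{align*}
Combining them with the coefficients $2,-\frac16,1$, we find
\[
\tfrac1{12}K^2=-\int w_s\bigl(y\cdot\nabla w+(2-\tfrac{|y|^2}6)w\bigr)\gamma\,dy.
\]
Integrating $w^2$ against $\nabla\cdot(|y|^2y\gamma)=(8|y|^2-\frac12|y|^4)\gamma$ shows that
$\||y|^2w\|_\gamma\ls K+\|w\|_\gamma$. Hence $K^2\ls\|w_s\|_\gamma(K+1)$, which is the first claim.
The first identity above can be written as
\begin{equation}\label{F6}
\F[w]=\tfrac16\bigl(\|\nabla w\|_\gamma^2+\|w\|_\gamma^2\bigr)-\tfrac13\textstyle\int w_sw\gamma\,dy,
\end{equation}
which bounds $\|\nabla w\|_\gamma$.

Let $c$ be the mean of $w$ on $\{1<|y|<4\}$.
Take a smooth radial $\varphi$ equal to $1$ on $B_1$ and to $-1$ outside $B_4$.
Outside the annulus we have $\nabla\cdot(\varphi y\gamma)\ge\gamma$.
Integrate $(w-c)^2$ against this divergence, and use Poincar\'e's inequality on the annulus.
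This gives $\|w-c\|_\gamma\ls K$.
Finally $\int w_s\gamma=\int(f(w)-w)\gamma$, so $|f(c)-c|\ls\|w_s\|_\gamma+K$.
The left side dominates $\frac12\operatorname{dist}(c,\{0,\pm1\})$.
\end{proof}

\begin{lem}\label{slice}
Let $w_n$ be such solutions, evaluated at times where $\|\pa_sw_n\|_\gamma\to0$.
Along a subsequence there is $\kappa\in\{0,\pm1\}$ such that $\|w_n-\kappa\|_\gamma\to0$,
the functions $V_n=\chi(w_n-\kappa)$ satisfy the hypotheses of Lemma \ref{struwe}, and
\[
\F[w_n]=\kappa^2\Ec+E[V_n]+o(1).
\]
If $w_n\ge0$, then $\kappa\in\{0,1\}$ and all profiles are ground states.
\end{lem}
\begin{proof}
Lemma \ref{poho} provides $\kappa$. With $h=w_n-\kappa$, it also gives $\|h\|_\gamma+K\to0$,
and it shows that $V_n$ is bounded in $H^1$. Since $|f(w_n)-f(\kappa)-f(h)|\le2|h|$, we have
\[
|\T(V_n)|\ls\bigl(|\pa_sw_n|+|y||\nabla w_n|+|h|\bigr){\bf 1}_{B_2}+h^2{\bf 1}_{B_2\setminus B_1}.
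\]
This tends to zero in $L^{3/2}\subset\dot H^{-1}$, because $h\to0$ in $H^1(B_2\setminus B_1)$.
Hence $E[V_n]=\frac16\|\nabla V_n\|_2^2+o(1)$.
From $|\gamma-\chi^2|\ls|y|^2\gamma$ we get $\|\nabla V_n\|_2^2=\|\nabla w_n\|_\gamma^2+o(1)$,
and \eqref{F6} gives the energy formula.
If $w_n\ge0$, then $(V_n)_-\le1$ and $\|V_n\|_2\to0$, so $\|(V_n)_-\|_3\to0$.
\end{proof}

\begin{lem}\label{ann}
There is $\delta>0$ with the following property. If $\int_{s-1}^s\|w_s\|_\gamma^2\le\delta$,
then $|w(y,s)|+|\nabla w(y,s)|\le C$ for $1\le|y|\le2$.
\end{lem}
\begin{proof}
After scaling and translation, $s=0$ and $w(y,-\log|t|)=|t|u(\sqrt{|t|}\,y,t)$ for $t<0$.
Let $\Omega=\{\frac12\le|x|\le3\}\times[-2,-1]$ and $0<\tau_0\le\frac14$.
Given $(a,t)\in\Omega$, choose $\tau\in[\tau_0,2\tau_0]$ such that
$\|w_s\|_\gamma^2\ls\delta/\tau_0$ at the time corresponding to $t-\tau$. At that time
\[
\F_{a,\tau}[u(t-\tau)]=\F_{a',\tau'}[w]\qquad\text{with }\tfrac14\le|a'|\le3,\quad
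\tfrac{\tau_0}3\le\tau'\le2\tau_0.
\]
The weight $e^{-|y-a'|^2/4\tau'}$ is at most $C\gamma$ everywhere, and at most $e^{-1/(512\tau_0)}$ on
$B_{1/8}$. Dropping the cubic term and using Lemma \ref{poho}, we get, for $\delta\ll\tau_0$,
\[
\F_{a',\tau'}[w]\ls e^{-1/(512\tau_0)}+K^2+\tau_0^{-1}\|w-\kappa\|_\gamma^2+\tau_0^2
\ls\tau_0^2+\tau_0^{-3/2}\delta^{1/2}.
\]
Let $\epsilon_0>0$. We choose first $\tau_0$ and then $\delta$ small. Then \eqref{GK} gives
\begin{equation}\label{small}
\frac1\tau\int u(x,t-\tau)^2e^{-\frac{|x-a|^2}{4\tau}}dx\le\epsilon_0
\quad\text{for all }(a,t)\in\Omega,\ 0<\tau\le\tau_0.
\end{equation}
Let $\mathfrak d=\min(|x|-\frac12,3-|x|,\sqrt{t+2})$, and let $(a,t)$ maximize $\mathfrak d^2|u|$ on $\Omega$.
Suppose that the maximum exceeds $4/\tau_0$, and put $r=|u(a,t)|^{-1/2}$.
Then $r\le\min(\frac12\mathfrak d(a,t),\sqrt{\tau_0})$, and $|u|\le4r^{-2}$ on $B_r(a)\times[t-r^2,t]$.
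By interior estimates, $|u|\ge\frac12r^{-2}$ on $B_{cr}(a)\times[t-c^2r^2,t]$ for an absolute $c\in(0,1)$.
This contradicts \eqref{small} with $\tau=c^2r^2$, if $\epsilon_0$ is a small absolute constant.
So $\mathfrak d^2|u|\le4/\tau_0$ on $\Omega$, and interior gradient estimates finish the proof.
\end{proof}

\subsection{Exclusion of Bubbles}
Let $u$ be as in Theorem \ref{t2}, and let $w_a$ be its rescaling around $(a,T)$.
By \eqref{GK}, the function $\Theta(s)=\sup_a\F[w_a(s)]$ is nonincreasing.
It is finite, because $u$ and $\nabla u$ are bounded at positive times.
If $u_0$ is not nonnegative, then $\Theta\le\Ent[u_0]<\EQ+\Ec$.

\begin{prop}\label{key}
We have $\Theta(s)<\EQ$ for large $s$.
\end{prop}
\begin{proof}
Suppose that $\Theta(s)\ge\EQ$ for all $s$.

\emph{Step 1: long intervals with little dissipation.}
Fix $\sigma_1>-\log T$ and put $M=\Theta(\sigma_1)$. Define
\[
A_j=2+\sup_{\sigma_j\le s\le\sigma_j+3}\|w_a(s)\|_\infty,\qquad
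L_j=j(3+\log A_j),\qquad\sigma_{j+1}=\sigma_j+L_j.
\]
These numbers do not depend on $a$. For each $n$ choose $a_n$ such that $w_n=w_{a_n}$ satisfies
$\F[w_n(\sigma_{2n})]\ge\EQ-\frac1n$. By \eqref{GK} there is $j=j_n\in[n,2n)$ with
\[
\int_{\sigma_j}^{\sigma_{j+1}}\|\pa_sw_n\|_\gamma^2\,ds\le\frac Mn.
\]
Choose $s_n\in[\sigma_j+1,\sigma_j+2]$ with $\|\pa_sw_n(s_n)\|_\gamma^2\le M/n$, and apply Lemma \ref{slice}.
Since $\F[w_n(s_n)]\ge\EQ-\frac1n$ and $\EQ>\Ec$, there are $J\ge1$ profiles.
If $u\ge0$, they are ground states and $\kappa\in\{0,1\}$.
Otherwise the bound $\Theta<\EQ+\Ec$ forces $J=1$ and $\kappa=0$,
and the profile is a ground state after a change of sign.

Every unit subinterval of $[\sigma_j,\sigma_{j+1}]$ contains a time at which
$\|\pa_sw_n\|_\gamma^2\le M/n$. On such a subinterval $w_n$ varies by $o(1)$ in $\|\cdot\|_\gamma$.
By Lemma \ref{poho} and continuity, $\|w_n-\kappa\|_\gamma\to0$ uniformly on $[\sigma_j,\sigma_{j+1}]$.
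Hence the function $\nu=\|\pa_sw_n\|_\gamma+K+\|w_n-\kappa\|_\gamma$ satisfies
\begin{equation}\label{nu}
\sup_{\sigma_j+1\le s\le\sigma_{j+1}}\int_{s-1}^s\nu^2\,ds'\to0\quad\text{as }n\to\infty.
\end{equation}

\emph{Step 2: localization.}
For $s\in[s_n,\sigma_{j+1}]$ put $h=w_n-\kappa$, $V=\chi h$ and
\[
b(t)=\frac\kappa{T-t},\qquad v(x,t)=\frac{V(y,s)}{T-t},\qquad y=\frac{x-a_n}{\sqrt{T-t}}.
\]
Either $\kappa=0$, or $\kappa=1$ and $h\ge-1$.
In both cases $f(w_n)-f(\kappa)=f(h)+2\kappa h+2\kappa h_-^2$. Therefore
\begin{gather*}
v_t=\T(v)+2bv+(T-t)^{-2}\tilde g(y,s),\\
\tilde g=(\chi-\chi^2)f(h)+2\kappa\chi h_-^2+(\tfrac12y\cdot\nabla\chi-\Delta\chi)h-2\nabla\chi\cdot\nabla h.
\end{gather*}
The function $\tilde g$ is supported in $\overline{B_2}$.
By Lemma \ref{ann}, $\|\tilde g\|_\infty\ls1$ and $\|\tilde g\|_2\ls\nu$.
Also $v_t=(T-t)^{-2}(V_s+V+\frac12y\cdot\nabla V)$. It follows that
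\begin{equation}\label{vL2}
\|v\|_2\ls\sqrt{T-t}\,\|h\|_\gamma,
\end{equation}
and that \eqref{mdef} holds with $m=C(T-t)^{-1/2}\nu$. Note that $m^2dt=C^2\nu^2ds$.

At $s=s_n$ the function $v$ has a decomposition with $\dd=o(1)$. We extend it by Lemma \ref{cont}.
As long as it exists, $|d\dd/ds|\ls\nu^2$, and $\dd\ls\nu^2$ by \eqref{c3}.
So $\dd=o(1)$ on $[s_n,s_n+1]$, and at later times
\[
\dd(s)\le\min_{[s-1,s]}\dd+C\int_{s-1}^s\nu^2\,ds'\ls\int_{s-1}^s\nu^2\,ds'.
\]
By \eqref{nu}, the decomposition exists on all of $[s_n,\sigma_{j+1}]$, with $\dd=o(1)$ uniformly.

\emph{Step 3: the scale cannot shrink.}
Equation \eqref{veq} holds with $g=2b\ep+(T-t)^{-2}\tilde g$.
By \eqref{riesz} and Lemma \ref{coer}, $[g]\ls(T-t)^{-1}(\nu+\nu^{1/2})$.
Thus the integral of $(m^2+[g])\,dt$ over any unit $s$-interval is $o(1)$.
From \eqref{Pb}, \eqref{pb} and \eqref{vL2} we get $\ell_1-\log\la_1=o(1)$ on $[s_n+1,\sigma_{j+1}]$.
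Since $b\ge0$, integration of \eqref{mono} gives
\[
\log\la_1\big|_{s=\sigma_{j+1}}\ge\log\la_1\big|_{s=s_n+1}-o(L_j).
\]
On the other hand, \eqref{c3} gives
\[
\la_1\big|_{s=\sigma_{j+1}}\ls e^{-\sigma_{j+1}/2},\qquad
\la_1\big|_{s=s_n+1}\gtrsim A_j^{-1/2}e^{-\sigma_j/2}.
\]
Hence $L_j\le\log A_j+C+o(L_j)$. This contradicts the definition of $L_j$ for large $n$.
\end{proof}

\subsection{Proof of Theorem \ref{t2}}
By Proposition \ref{key} there is $t_0\in(0,T)$ with $\sup_a\F_{a,T-t_0}[u(t_0)]<\EQ$.
Since $u(t_0)$ and $\nabla u(t_0)$ are bounded, $\F_{a,\tau}[u(t_0)]$ is continuous in $\tau$,
uniformly in $a$. By \eqref{GK} there are $\Theta_0<\EQ$ and $\delta>0$ such that
\begin{equation}\label{below}
\F_{a,T'-t}[u(t)]\le\Theta_0\quad\text{for all }a\in\R^6,\ T'\in[T-\delta,T],\ t\in[t_0,T').
\end{equation}
For large $n$, let $t_n$ be the first time after $t_0$ at which $\|u(t)\|_\infty=2^n$.
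If $2^n(t_{n+1}-t_n)$ is bounded, the blowup is of type I.

Suppose that $2^n(t_{n+1}-t_n)\to\infty$ along a subsequence.
Choose $x_n$ with $|u(x_n,t_n)|\ge2^{n-1}$.
Along a further subsequence, $2^{-n}u(x_n+2^{-n/2}x,t_n+2^{-n}t)$ converges locally in $C^1$,
with uniformly bounded gradients, to a solution $\bar u$ on $\R^6\times\R$.
It satisfies $|\bar u|\le2$ and $|\bar u(0,0)|\ge\frac12$.
By \eqref{below} and dominated convergence, $\F_{a,\tau}[\bar u(t)]\le\Theta_0$ for all $a,\tau,t$.

Let $\bar w$ be the rescaling of $\bar u$ around $(0,0)$.
By \eqref{GK} there are $s_n\to-\infty$ with $\|\bar w_s(s_n)\|_\gamma\to0$. We apply Lemma \ref{slice}.
Since $\Theta_0<\EQ$, there are no profiles, and $\F[\bar w(s_n)]\to\kappa^2\Ec$.
If $\kappa=0$, then \eqref{GK} gives $\bar w\equiv0$, which contradicts $\bar u(0,0)\ne0$.
If $|\kappa|=1$, we use that $\bar u$ exists for all time.
For any $R>0$, apply \eqref{GK} to $\bar u$ at time $-e^{-s_n}$ with $T'=(R-1)e^{-s_n}$. This gives
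\[
\frac1R\int\bar w(y,s_n)^2e^{-\frac{|y|^2}{4R}}dy\le C\Theta_0^{2/3}.
\]
By Fatou's lemma, $(4\pi)^3R^2\le C\Theta_0^{2/3}$, which is false for large $R$. This proves (C).

Finally, let $u_0\in\dot H^1$, and suppose that $E[u(t)]$ is bounded below. Then
$\int_0^T\|u_t\|_2^2\,dt<\infty$.
Take $\tau_n\to0$ and $x_n$ with $\tau_n|u(x_n,T-\tau_n)|\ge\frac12$.
By (C), a subsequence of $\tau_nu(x_n+\sqrt{\tau_n}x,T+\tau_nt)$ converges on $\R^6\times(-\infty,0)$
to a nonzero solution $\bar u$ with $|\bar u|\le C/|t|$.
The integral $\iint u_t^2$ is scale invariant, so $\bar u_t=0$.
Letting $t\to-\infty$ gives $\bar u=0$, a contradiction.\qed

\section{Threshold Solutions and Admissible Scales}
\subsection{Proof of Theorem \ref{t3}}
Since $E\le\Ent$, the trichotomy follows from Theorems \ref{t1} and \ref{t2}.
Let $\mathcal O_0\subset\dot H^1$ be the set of data satisfying (A).
Let $\mathcal O_1$ be the set of data for which $E[u(t)]<0$ at some time.
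Both sets are open, and they are disjoint by \eqref{Epos}.
By Theorem \ref{t2}, data in $\mathcal A\setminus(\mathcal O_0\cup\mathcal O_1)$ satisfy (B). Hence
\begin{equation}\label{path}
\text{every path in $\mathcal A$ from $\mathcal O_0$ to $\mathcal O_1$ contains a datum satisfying (B).}
\end{equation}
We have $\alpha\phi\in\mathcal O_0$ for small $\alpha$, and $E[\alpha\phi]<0$ for large $\alpha$.
So some $\alpha^*\phi$ satisfies (B).

Let $u_\alpha$ be the solution with datum $\alpha\phi$.
For $\alpha<\alpha'$ the function $\frac{\alpha'}\alpha u_\alpha$ is a subsolution, so
$u_{\alpha'}\ge\frac{\alpha'}\alpha u_\alpha$.
By Theorem \ref{t1}, the $L^3$ norm of a nonnegative global solution tends to $0$ or to $\|\Q\|_3$.
For $\alpha^*$ the limit is $\|\Q\|_3$.
Therefore $u_\alpha$ is not global for $\alpha>\alpha^*$, and it satisfies (A) for $\alpha<\alpha^*$.\qed

\subsection{Proof of Theorem \ref{t4}}
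Assume (i). Then $E[u(t)]\to\EQ$, so (B) holds with $\iota=1$.
By \eqref{law2}, $\la/\mu\to1$ for a function of the form $\mu(t)=c\exp(\frac54\int_1^tb)$.
By \eqref{theta}, $\int_1^\infty tb^2dt<\infty$. If $u\ge0$, then $b\ge0$ and $\mu$ is nondecreasing.

Assume (ii). Put $\varphi(s)=\log\mu(e^{2s})$ for $s\ge0$, and extend it by a constant for $s<0$.
Then $\varphi'\in L^2(\R)$.
Let $\tilde\varphi$ be the convolution of $\varphi$ with a fixed nonnegative, compactly supported mollifier.
Then $\tilde\varphi'\in H^1(\R)$, and $\tilde\varphi(s)-\varphi(s)\to0$ as $s\to\infty$. Define
\[
h(x)=\tfrac{16}5|x|^{-2}\tilde\varphi'(\log|x|)\bigl(1-\chi(x/R)\bigr).
\]
We have $\|\nabla h\|_2^2\ls\int_{\log R}^\infty(\tilde\varphi'^2+\tilde\varphi''^2)\,ds$,
which tends to zero as $R\to\infty$.
Since the unit sphere in $\R^6$ has area $\pi^3$, for every $\alpha$ we have
\begin{equation}\label{htail}
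\frac5{16\pi^3}\int_{1<|x|<\sqrt t}\frac{\alpha\Q+h}{|x|^4}dx=\log\mu(t)+{\rm const}+o(1).
\end{equation}
Fix $\delta>0$ such that $\Ent[\alpha\Q]<\frac{23}{18}\EQ$ for $|\alpha-1|\le\delta$.
For $\phi=\Q$ the threshold in Theorem \ref{t3} is $\alpha^*=1$.
So $(1-\delta)\Q\in\mathcal O_0$ and $(1+\delta)\Q\in\mathcal O_1$.
For large $R$, the segment $\{\alpha\Q+h;\ |\alpha-1|\le\delta\}$ lies in $\mathcal A$ and joins
$\mathcal O_0$ to $\mathcal O_1$. By \eqref{path}, one of its points $u_0$ satisfies (B).

Since $u_0\ge-|h|$ and $-|h|\in\mathcal O_0$, comparison gives $\|u(t)_-\|_3\to0$, so $\iota=1$.
By \eqref{htail}, the scale of $u$ is asymptotic to $c\mu(t)$ for some $c>0$.
Condition (ii) implies $\mu(c^2t)/\mu(t)\to1$.
Hence the solution $c^2u(cx,c^2t)$ satisfies (i).
If $\mu$ is nondecreasing, then $h\ge0$ and this solution is positive.\qed

\section{Appendix}
\subsection*{Proof of Lemma \ref{int}}
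(i) Let $\varrho=a_1+a_2+|x_1-x_2|$. The sum of $a_1+|x-x_1|$ and $a_2+|x-x_2|$ is at least $\varrho$.
Where the second is the larger, the product is at most $C|x-x_1|^{-4}(\varrho+|x-x_1|)^{-4}$.
For $\frac34<q<\frac32$, the $L^q$ norm of this function is $C\varrho^{6/q-8}$.
The other region is symmetric.

(ii) This follows from $r_i+r_j\gtrsim d_{ij}$.

(iii) We use $r_i^{-8}r_j^{-4}=20\int_0^\infty s(r_i^2+sr_j^2)^{-6}ds$.
Completing the square, for some point $x_s$ we have
\[
r_i^2+sr_j^2=\frac{1+s}{24}|x-x_s|^2+\frac{\la_i^2+sd_{ij}^2+s^2\la_j^2}{1+s}.
\]
Integrate in $x$ and replace $s$ by $s\la_i/\la_j$. With an absolute constant $c>0$ this gives
\[
I_{ij}=\mathcal I(\sigma):=c\int_0^\infty\frac{s\,ds}{(1+\sigma s+s^2)^3},\qquad
\sigma=\frac{d_{ij}^2}{\la_i\la_j}=q_{ij}^{-1/2}\ge2.
\]
Put
\[
\omega_{ij}=-\sigma\mathcal I'(\sigma)
=\frac{3c}{\sigma^2}\int_0^\infty\frac{s^2\,ds}{(1+s+\sigma^{-2}s^2)^4}\approx q_{ij}.
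\]
The claims follow from $\pa_{\la_i}\log\sigma=2\la_id_{ij}^{-2}-\la_i^{-1}$ and
$|\nabla_{z_i}\log\sigma|\ls d_{ij}^{-1}$.\qed

\begin{thebibliography}{99}\small
\bibitem{Ar} S. Aryan, Continuous-in-time bubbling for the energy-critical heat flow, arXiv:2512.18840.
\bibitem{BC} A. Bahri, J.-M. Coron, On a nonlinear elliptic equation involving the critical Sobolev
exponent: the effect of the topology of the domain, Comm. Pure Appl. Math. 41 (1988).
\bibitem{BeC} V. Benci, G. Cerami, Existence of positive solutions of the equation
$-\Delta u+a(x)u=u^{(N+2)/(N-2)}$ in $\R^N$, J. Funct. Anal. 88 (1990).
\bibitem{BE} G. Bianchi, H. Egnell, A note on the Sobolev inequality, J. Funct. Anal. 100 (1991).
\bibitem{BrC} H. Brezis, T. Cazenave, A nonlinear heat equation with singular initial data,
J. Anal. Math. 68 (1996).
\bibitem{CGS} L. Caffarelli, B. Gidas, J. Spruck, Asymptotic symmetry and local behavior of semilinear
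elliptic equations with critical Sobolev growth, Comm. Pure Appl. Math. 42 (1989).
\bibitem{CMR} C. Collot, F. Merle, P. Rapha\"el, Dynamics near the ground state for the energy critical
nonlinear heat equation in large dimensions, Comm. Math. Phys. 352 (2017).
\bibitem{FK} M. Fila, J. R. King, Grow up and slow decay in the critical Sobolev case,
Netw. Heterog. Media 7 (2012).
\bibitem{GK1} Y. Giga, R. V. Kohn, Asymptotically self-similar blow-up of semilinear heat equations,
Comm. Pure Appl. Math. 38 (1985).
\bibitem{GK2} Y. Giga, R. V. Kohn, Characterizing blowup using similarity variables,
Indiana Univ. Math. J. 36 (1987).
\bibitem{GNT} S. Gustafson, K. Nakanishi, T.-P. Tsai, Asymptotic stability, concentration, and oscillation
in harmonic map heat-flow, Landau--Lifshitz, and Schr\"odinger maps on $\R^2$, Comm. Math. Phys. 300 (2010).
\bibitem{H1} J. Harada, A type II blowup for the six dimensional energy critical heat equation,
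Ann. PDE 6 (2020).
\bibitem{H2} J. Harada, Dynamics near the ground state for the Sobolev critical Fujita type heat equation
in 6D, arXiv:2412.04049.
\bibitem{H3} J. Harada, Oscillatory behavior of solutions to the critical Fujita equation in 6D,
arXiv preprint, November 2025.
\bibitem{JK} U. Jeong, T. Kim, Classification for the $2$-equivariant harmonic map heat flow and the radial
energy-critical nonlinear heat equation in dimension $6$, arXiv:2609.27683.
\bibitem{KM1} K. Kim, F. Merle, On classification of global dynamics for energy-critical equivariant harmonic
map heat flows and radial nonlinear heat equation, Comm. Pure Appl. Math. (2025).
\bibitem{KM2} K. Kim, F. Merle, Rigidity results in multi-bubble dynamics for non-radial energy-critical heat
equation, arXiv:2601.12517.
\bibitem{QS} P. Quittner, Ph. Souplet, Superlinear Parabolic Problems, 2nd ed., Birkh\"auser, 2019.
\bibitem{St} M. Struwe, A global compactness result for elliptic boundary value problems involving limiting
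nonlinearities, Math. Z. 187 (1984).
\bibitem{WW} K. Wang, J. Wei, Refined blowup analysis and nonexistence of Type II blowups for an energy
critical nonlinear heat equation, arXiv:2101.07186.
\end{thebibliography}
\end{document}
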